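# From GL(2,F) to reductive groups: admissible representations of type FP∞

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $F$ be a finite extension of $\mathbf Q_p$ and $k$ an algebraic extension of $\mathbf F_p$. Let $G$ be the group of $F$-points of a connected reductive $F$-group, $r$ its semisimple $F$-rank, and $B=ZU$ a minimal parabolic subgroup. Representations are smooth, with coefficients in $k$.

For $G=GL(2,F)$, Vignéras [Vig], building on work of Hu [Hu], proved that an admissible representation of finite presentation has finite length and finitely presented subquotients. She attached to it a finite representation of $\mathrm{Gal}_{\mathbf Q_p}$. Schraen [Sch] for $[F:\mathbf Q_p]=2$, and Wu [Wu] for all $F\ne\mathbf Q_p$, then showed that no supersingular representation of $GL(2,F)$ is finitely presented. Their arguments rely on the tree and on coherent rings. Here $G$ is arbitrary.

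We say that $V$ is *of type* $FP_\infty$ if it has a resolution
$$\cdots\to \mathrm{ind}_K^G W_1\to \mathrm{ind}_K^G W_0\to V\to 0$$
with $K$ compact open and all $W_i$ finite-dimensional. For $r=1$ and $V$ admissible, this is equivalent to finite presentation (Lemma 2).

Let $\mathcal O(G)$ be the category of representations of finite length whose irreducible subquotients occur in principal series $\mathrm{Ind}_B^G\sigma$, with $\sigma$ a finite-dimensional representation of $Z$. We write $\operatorname{Dim}V$ for the Gelfand–Kirillov dimension of an admissible $V$.

The main theorem is the following.

**Theorem 1.**

1) *Suppose $F\neq\mathbf Q_p$. A representation of $G$ is admissible and of type $FP_\infty$ if and only if it belongs to $\mathcal O(G)$. In particular it then has finite length, all its subquotients are of type $FP_\infty$, and none is supersingular if $r\geq1$.*

2) *Suppose $F\neq\mathbf Q_p$, $k$ finite, and $G$ split with connected centre. Breuil's generalization of Colmez's functor gives an exact contravariant functor from the abelian category of admissible representations of type $FP_\infty$ to the finite representations of $\mathrm{Gal}_{\mathbf Q_p}$.*

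3) *Suppose $F=\mathbf Q_p$. A supersingular irreducible subquotient $\pi$ of an admissible representation of type $FP_\infty$ has $\operatorname{Dim}\pi=r$. There is no such $\pi$ if the derived group is almost simple and isotropic, has a one-dimensional highest root group, and is not split of type $A$ or $C$.*

4) *If $r=1$, then for every $F$ an admissible representation of finite presentation has finite length.*

Thus 1) is a complete classification for every reductive group over every $F\ne\mathbf Q_p$. Some cases remain undecided:

- For $r\ge2$, we do not know whether finite presentation can replace $FP_\infty$.
- Over $\mathbf Q_p$ the classification is incomplete. For $GL(n,\mathbf Q_p)$ with $n\geq3$, we exclude all supersingular representations except possible ones of the minimal dimension $n-1$.
- Local fields of characteristic $p$ are not treated.

The proof rests on two technical theorems. Call a bounded complex *admissible* if its cohomology is. Let $\mathbb S$ be the derived smooth dual, and $J_P$ the left adjoint of derived parabolic induction from $P=MN$. Let $\mathcal U^c(G)$ be the space of functions on $G$ that are bi-invariant under some open subgroup and compactly supported modulo the centre.

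**Theorem 2.** *Let $X$ be an admissible complex of type $FP_\infty$. There is an exact triangle of admissible complexes*
$$\mathbb D_GX\to \mathbb S X\to \partial X$$
*with the following properties.*

a) *$H^i(\mathbb D_GX)=\mathrm{Ext}^i_G(X,\mathcal U^c(G))$. This vanishes for $i>r$ if $X$ has no cohomology in negative degrees.*

b) *$\partial X$ is a successive extension of complexes indexed by the standard parabolic subgroups $P\neq G$. The complex indexed by $P$ has cohomology $\mathrm{Ind}_{P^-}^G H^i(\mathbb D_MJ_PX)$.*

For each isotropic almost simple factor of $G$, let $G_j\subset G$ be the normal subgroup generated by its unipotent elements.

**Theorem 3.** *Let $r\geq 1$ and let $V$ be admissible. Suppose that $\operatorname{Dim} V<r$, or that $\operatorname{Dim} V= r$ and $F\neq\mathbf Q_p$. Then $V$ has a finite filtration such that each graded piece is fixed by one of the $G_j$.*

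Theorem 2 shows that, up to parabolically induced pieces, an admissible representation of type $FP_\infty$ has dimension at most $r$. Theorem 3 shows that this is too small when $F\neq\mathbf Q_p$.

Theorem 2 is a mod $p$ analogue of the comparison between cohomological duality and the contragredient [SSt]. The description of functions at infinity follows Bezrukavnikov and Kazhdan [BK]. The nearest mod $p$ result we know is Sorensen's vanishing theorem for smooth duals of compact inductions [Sor].

Theorem 3 is a Bernstein inequality; for coefficients of characteristic zero see [AW]. Its proof uses a quantitative form of Chai's rigidity theorem [Cha], Moore determinants as in [AWZ], and an interpolation estimate as in [Ars].

For $GL(2,F)$, finite length [DLLM] and the exact dimension [ZH] are known under a Casimir condition. For $GL(n,F)$ with $n\geq3$, some universal supersingular modules are known to be non-admissible [FLLMR]. We do not use these three results.

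## 2. Smooth representations of type FP∞

### 2.1 Notation and known results

Let $A$ be a maximal split torus with centralizer $Z$, and $\Delta$ the set of simple roots. For $I\subset\Delta$, let $P_I=M_IN_I$ be the standard parabolic subgroup whose Levi subgroup has simple roots $I$. Let $K$ be a special maximal compact subgroup adapted to $A$.

Fix a small $K$-stable $\mathbf Z_p$-lattice $\mathfrak L\subset\operatorname{Lie}G$ with $[\mathfrak L,\mathfrak L]\subset p^2\mathfrak L$, and put $K_n=\exp(p^n\mathfrak L)$. Dimensions of groups are taken over $\mathbf Q_p$. We use the following facts.

**(A)** Admissible representations are dual to finitely generated $k[[K_1]]$-modules, so they form an artinian Serre subcategory. One has $\dim_kV^{K_n}=O(p^{n\operatorname{Dim}V})$. The dimension of an extension is the larger of the two dimensions, and $\operatorname{Dim}V=0$ means that $V$ is finite-dimensional.

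**(B)** ([Koh, §§3–4], [SSo]) The functor $\mathbb S=R\underline{\mathrm{Hom}}(-,k)$ satisfies $\mathrm{Hom}(Y,\mathbb SX)=\mathrm{Hom}(Y\otimes X,k)$, and it is an involution on admissible complexes. Write $S^i=H^i\mathbb S$. For admissible $V$ and $\tau$, one has $S^iV=0$ for $i<0$, and
$$\operatorname{Dim}S^iV\le i,\qquad S^i(\mathrm{Ind}_P^G\tau)\simeq \mathrm{Ind}_P^G(\chi_P\otimes S^{i-\dim N}\tau)$$
for a character $\chi_P$. A bounded complex $X$ is admissible if and only if $H^*(K_1,X)$ is finite-dimensional. The space $H^i(K_1,\mathbb SX)$ is the linear dual of $H^{\dim G-i}(K_1,X)$.

**(C)** ([Hey, Theorems A–C]) The functor $J_P$ exists and preserves bounded complexes and admissible complexes.

**(D)** ([AHHV], [HV]) Let $\sigma$ be a finite-dimensional irreducible representation of $Z$. The constituents $I(\sigma,Q)$ of $\mathrm{Ind}_B^G\sigma$ are indexed by the standard parabolic subgroups $Q$ to which $\sigma$ extends. The constituents of $\mathrm{Ind}_Q^G\sigma$ are the $I(\sigma,Q')$ with $Q'\supset Q$, each occurring once. An irreducible admissible representation is supersingular if and only if it is not a subquotient of $\mathrm{Ind}_P^G\tau$ with $P\neq G$ and $\tau$ irreducible admissible.

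**(E)** ([Pra]) An unbounded open subgroup of $G_j$ equals $G_j$.

### 2.2 The finiteness condition

**Definition.** A bounded complex $X$ of representations of a $p$-adic Lie group is *of type* $FP_\infty$ if every functor $\mathrm{Ext}^i(X,-)$ commutes with filtered colimits of representations.

The commutation then also holds for filtered systems of complexes with a common lower bound. The complexes of type $FP_\infty$ form a triangulated subcategory, stable under tensoring with finite-dimensional representations.

**Lemma 1.**

a) *For a representation, this definition agrees with that of the introduction.*

b) *If $X$ is of type $FP_\infty$ and $\tau$ is countable, then $\mathrm{Ext}^i(X,\tau)$ is countable.*

c) *The functors $J_P$, and restriction to a closed cocompact subgroup, preserve type $FP_\infty$.*

d) *A representation $V$ of $G$ is of type $FP_\infty$ if $V|_B$ is.*

*Proof.* The functor $\mathrm{Ext}^i_G(\mathrm{ind}_K^GW,-)=H^i(K,W^*\otimes-)$ commutes with filtered colimits and preserves countability. So a resolution implies the condition on Ext.

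Conversely, let $X$ be of type $FP_\infty$, with top cohomology $H^b$. Then $\mathrm{Hom}(H^b,-)$ commutes with filtered colimits. Applying it to the quotients of $H^b$ by finitely generated subrepresentations shows that $H^b$ is finitely generated. Hence some morphism $\mathrm{ind}_K^GW[-b]\to X$ is surjective on $H^b$. Its cone is of type $FP_\infty$ and lies in degrees $<b$. Iteration gives a) and b).

The functors in c) have exact right adjoints that commute with filtered colimits. In d), $V$ is finitely generated, and by c) the kernel of a surjection $\mathrm{ind}_K^GW\to V$ again satisfies the hypothesis. ∎

**Lemma 2** (compare [Sho]). *If $r=1$, an admissible representation $V$ of finite presentation is of type $FP_\infty$.*

*Proof.* Let $x_0$ be a vertex of the tree, and $V_0\subset V$ a finite-dimensional generating subspace stable under the stabilizer of $x_0$. Choose $\rho$ such that the relations are generated by relations supported within distance $\rho$ of $x_0$. For a vertex $x$ and an edge $\{x,y\}$, put
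$$V_x=\sum_{d(gx_0,x)\le\rho}gV_0,\qquad V_{\{x,y\}}=V_x\cap V_y .$$
The boundary map $C_1\to C_0$ of this coefficient system is injective, because the transition maps are injective and the graph is a tree. Its cokernel is generated by $V_0$ and satisfies the relations of $V$, so it equals $V$. Finally, $C_0$ and $C_1$ are finite sums of compact inductions of finite-dimensional representations of open subgroups that are compact modulo the centre. These are of type $FP_\infty$. ∎

**Proposition 1.** *The objects of $\mathcal O(G)$ are admissible and of type $FP_\infty$. The functors $S^i$ preserve $\mathcal O(G)$.*

*Proof.* By (D) and descending induction on $Q$, it suffices to treat $\mathrm{Ind}_Q^G\sigma$ with $\sigma$ finite-dimensional. The assertion on $S^i$ then follows from (B).

The restriction of $\mathrm{Ind}_Q^G\sigma$ to $B$ has a finite Bruhat filtration. Each graded piece is the tensor product of a finite-dimensional representation with some $C_c^\infty(U/U')$. Here $U=U''U'$, where $U'$ and $U''$ are the intersections of $U$ with the unipotent radicals of two opposite minimal parabolic subgroups containing $Z$.

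Choose $t\in A$ strictly contracting $U''$ and strictly expanding $U'$. Put $U_n=t^n(U\cap K)t^{-n}=U''_nU'_n$. The maps
$$k[U/U_n]\to C_c^\infty(U/U'),\qquad uU_n\mapsto 1_{uU''_nU'},$$
are compatible with the transition maps $T(uU_n)=\sum_{x\in U_n''/U''_{n+1}}uxU_{n+1}$.

They induce an isomorphism on the colimit. Surjectivity is clear. For injectivity, let $u,u'$ lie in a fixed compact set. For $n$ large, $uU_n''U'$ meets $u'U_n''U'$ only if $uU_n=u'U_n$, because the $U'_n$ exhaust $U'$.

Let $Z_0$ be the maximal compact subgroup of $Z$, and $B^\flat=UZ_0t^{\mathbf Z}$. We obtain an exact sequence
$$0\to \mathrm{ind}_{U_0Z_0}^{B^\flat}k\xrightarrow{\,1-T\,}\mathrm{ind}_{U_0Z_0}^{B^\flat}k\to C_c^\infty(U/U')\to0 .$$
So $C_c^\infty(U/U')$ is of type $FP_\infty$ over $B^\flat$. The quotient $B/B^\flat$ is a finitely generated abelian group, so the same holds over $B$ by the Hochschild–Serre spectral sequence. Lemma 1 d) concludes. ∎

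## 3. Functions on G at infinity

### 3.1 The filtration

Let $\mathcal U$ be the space of functions $G\to k$ that are bi-invariant under some open subgroup. The group $G\times G$ acts by $((x,y)f)(g)=f(x^{-1}gy)$.

For $g\in KzK$ with $z\in Z$ dominant, and $\alpha\in\Delta$, put $h_\alpha(g)=\mathrm{val}\,\alpha(z)$. Here $\mathrm{val}\circ\alpha$ is extended from $A$ to a homomorphism $Z\to\mathbf Q$. The difference $h_\alpha(xgy)-h_\alpha(g)$ is bounded when $x,y$ stay in a compact set.

For $I\subset\Delta$, let $\mathcal U_I$ be the subrepresentation of functions on whose support the $h_\alpha$, $\alpha\in I$, are bounded. Thus $\mathcal U_\emptyset=\mathcal U$ and $\mathcal U_\Delta=\mathcal U^c(G)$. Multiplying by characteristic functions of sets defined by the $h_\alpha$ shows that $\mathcal U/\mathcal U^c(G)$ has a finite filtration with graded pieces
$$\mathcal G_I=\mathcal U_I\Big/\sum_{\alpha\notin I}\mathcal U_{I\cup\{\alpha\}},\qquad I\neq\Delta .$$

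Fix $I\neq\Delta$ and write $P=MN$ for $P_I$. The Cartan decomposition of $M$ defines in the same way functions $h^M_\alpha$ on $M$, for all $\alpha\in\Delta$. For $R\geq0$, put
$$M_R=\{m\in M: h_\alpha^M(m)\ge R\text{ for all }\alpha\notin I\}.$$
On $M_R$ we have $h^M_\alpha=h_\alpha$. As $R\to\infty$, conjugation by $m\in M_R$ contracts $N$ uniformly on compact sets, and conjugation by $m^{-1}$ contracts $N^-$.

Let $\mathcal G^M$ be the quotient of $\mathcal U^c(M)$ by the functions that vanish on some $M_R$. We call its elements germs.

**Proposition 2.** *There is an isomorphism $\mathcal G_I\simeq \mathrm{Ind}_{P^-\times P}^{G\times G}\mathcal G^M$.*

*Proof.* For $f\in\mathcal U_I$, let $\tilde f(g_1,g_2)$ be the germ of $m\mapsto f(g_1^{-1}mg_2)$. By the contraction property and the bi-invariance of $f$, the function $\tilde f$ is left invariant under $N^-\times N$. So $f\mapsto\tilde f$ is an equivariant map to the induced representation.

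If $\tilde f=0$, then $f$ vanishes on $KM_RK$ for some $R$. This means that $f\in\sum_{\alpha\notin I}\mathcal U_{I\cup\{\alpha\}}$. The converse is clear, so it remains to prove surjectivity.

Let $\varphi\in\mathcal U^c(M)$. Let $J=J^+J_MJ^-\subset K$ be a compact open subgroup with an Iwahori decomposition, such that $\varphi$ is $J_M$-bi-invariant. For $R$ large and $m\in M_R$, we have
$$JmJ=J^+(J_MmJ_M)J^-,\qquad\text{hence}\qquad JmJ\cap M=J_MmJ_M .$$
We may therefore define $f\in\mathcal U_I$ by $f(jmj')=\varphi(m)$ on $JM_RJ$ and $f=0$ elsewhere. Then $\tilde f$ is $J\times J$-invariant, and $\tilde f(1,1)$ is the germ of $\varphi$.

We claim that $\tilde f$ is supported in $P^-J\times PJ$. As $\varphi$ and $J$ vary, such functions generate the induced representation, so the claim finishes the proof.

Suppose $\tilde f(g_1,g_2)\neq0$. There are sequences with
$$g_1^{-1}m_ig_2=j_im_i'j_i',\qquad j_i,j_i'\in J .$$
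Here $m_i,m_i'$ lie in a subset of $M$ that is compact modulo its centre, and they eventually lie in every $M_R$. Passing to a subsequence, $a_i=g_1j_i$ tends to some $a\in g_1J$, and $b_i=g_2j_i'^{-1}$ tends to some $b\in g_2J$. We have $m_ib_i=a_im_i'$.

Choose a subspace $E\subset\operatorname{Lie}G$ such that $E$ and $\mathrm{Ad}(b)E$ are both complementary to $\operatorname{Lie}P$. The operators $\mathrm{Ad}(m_i)$ are bounded on $\operatorname{Lie}P$, and their inverses tend to $0$ on $\mathfrak n^-=\operatorname{Lie}N^-$. The same holds for $m'_i$. Hence, in the Grassmannian,
$$\mathrm{Ad}(m_ib_i)E\to\mathfrak n^-,\qquad \mathrm{Ad}(a_im_i')E\to\mathrm{Ad}(a)\mathfrak n^- .$$
So $a$ normalizes $\mathfrak n^-$, that is, $a\in P^-$. The same argument applied to the inverse equation gives $b\in P$. ∎

### 3.2 Extension groups

Below, Ext is taken for the second factor of $G\times G$. The first factor acts on the result.

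**Lemma 3.** *For every representation $V$ and every $i>r$, we have $\mathrm{Ext}^i_G(V,\mathcal U^c(G))=0$.*

*Proof.* The chain complex of the reduced building, tensored with $V$, is a resolution of $V$ of length $r$. Its terms are compactly induced from stabilizers $G_x$ of facets. So it suffices to show that $\mathcal U^c(G)$ is injective over $G_x$.

The group $G_x$ has arbitrarily small open normal subgroups, with finitely generated virtually abelian quotients. Hence its category of representations is locally noetherian. Cutting functions along the cosets $gG_x$ shows that $\mathcal U^c(G)$ is a direct sum of copies of the injective object $\mathrm{Ind}_{\{1\}}^{G_x}k$. It is therefore injective. ∎

**Lemma 4.** *Let $X$ be of type $FP_\infty$. Suppose that the split centre of $M$ acts locally finitely on the cohomology of $J_PX$. Then*
$$\mathrm{Ext}^i_G(X,\mathcal G_I)\simeq \mathrm{Ind}_{P^-}^G\,\mathrm{Ext}^i_M(J_PX,\mathcal U^c(M)).$$

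*Proof.* By Proposition 2, the algebra $C^\infty(P^-\backslash G)$ acts on $\mathcal G_I$, and the action commutes with the second factor. The functor $\mathrm{Ext}^i_G(X,-)$ commutes with filtered colimits. So the left side is a smooth representation of $G$ with a compatible unital action of this algebra. It is therefore induced from its stalk at the base point, which is
$$\mathrm{Ext}^i_G(X,\mathrm{Ind}_P^G\mathcal G^M)=\mathrm{Ext}^i_M(J_PX,\mathcal G^M).$$

The kernel of $\mathcal U^c(M)\to\mathcal G^M$ is $\sum_{\alpha\notin I}\mathcal N_\alpha$, where $\mathcal N_\alpha$ consists of the functions on whose support $h^M_\alpha$ is bounded above. Choose $z$ in the split centre of $M$ with $\mathrm{val}\,\alpha(z)>0$ and $\mathrm{val}\,\beta(z)=0$ for $\beta\in\Delta$, $\beta\ne\alpha$. Right translation by $z$ extends to an action of the field $k((z))$ on $\mathcal N_\alpha$. This action preserves the intersection of $\mathcal N_\alpha$ with any sum of other $\mathcal N_\beta$.

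So the kernel has a finite filtration such that, on each graded piece $\tau$, all nonzero polynomials in some central element $z$ are invertible. Localization at these polynomials is exact and kills the cohomology of $J_PX$. Hence $\mathrm{Ext}_M^*(J_PX,\tau)=0$, and we may replace $\mathcal G^M$ by $\mathcal U^c(M)$. ∎

## 4. The two dualities

For a bounded complex $X$, let $T_X$ be the right adjoint of the functor $Y\mapsto Y\boxtimes X$, which goes from the derived category of $G$ to that of $G\times G$. If $\mathcal I^\bullet$ is an injective resolution of $W$, then
$$T_X(W)=\varinjlim_n\mathrm{Hom}^\bullet_G\big(X,(\mathcal I^\bullet)^{K_n\times1}\big).$$
The terms of $(\mathcal I^\bullet)^{K_n\times1}$ are injective over the second factor. So if $X$ is of type $FP_\infty$, then $H^iT_X(W)=\mathrm{Ext}^i_G(X,W)$.

**Lemma 5.** *We have $T_X(\mathcal U)\simeq\mathbb SX$.*

*Proof.* The representation $\mathcal U$ is the smooth induction of $k$ from the diagonal $G\subset G\times G$. It suffices to show that the higher derived inductions of $k$ vanish. Indeed, we then have
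$$\mathrm{Hom}(Y,T_X\mathcal U)=\mathrm{Hom}(Y\boxtimes X,\mathcal U)=\mathrm{Hom}(Y\otimes X,k).$$

The $i$-th derived induction is the colimit over $n$ of products of groups $H^i(g_1K_ng_1^{-1}\cap g_2K_ng_2^{-1},k)$. The transition maps are restrictions. The intersection is the uniform group $\exp(p^n\mathfrak L')$, where $\mathfrak L'=\mathrm{Ad}(g_1)\mathfrak L\cap\mathrm{Ad}(g_2)\mathfrak L$.

By Lazard's theorem, its cohomology is the exterior algebra on $H^1$. Restriction to its subgroup of $p$-th powers $\exp(p^{n+1}\mathfrak L')$ kills $H^1$. So the transition maps vanish for $i>0$. ∎

Put $\mathbb D_GX=T_X(\mathcal U^c(G))$ and $\partial X=T_X(\mathcal U/\mathcal U^c(G))$. We prove Theorem 2 under a weaker hypothesis, which will be needed in Section 6.

**Proposition 3.** *Let $X$ be of type $FP_\infty$. Suppose that for every standard parabolic subgroup $P=MN$, including $G$, the split centre of $M$ acts locally finitely on the cohomology of $J_PX$. Then $X$ is admissible, and the conclusions of Theorem 2 hold.*

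By (C), an admissible complex of type $FP_\infty$ satisfies this hypothesis.

*Proof.* Lemmas 3, 4 and 5 give the triangle and the properties a), b). We prove admissibility by induction on $r$. By transitivity and Lemma 1 c), each $J_PX$ satisfies the hypothesis for $M$. So $\partial X$ is admissible by induction.

We show that $H^i(\mathbb D_GX)$ is countable. Let $z_1,\dots,z_c$ be a basis of a cocompact lattice in the split centre of $G$. The localization of $X$ at the nonzero polynomials in $z_j$ is acyclic. As $X$ is of type $FP_\infty$, some nonzero polynomial $f_j(z_j)$ kills $\mathrm{id}_X$.

As a module over the lattice, $\mathcal U^c(G)$ is a filtered union of direct sums of copies of the space of all functions on the lattice. So $f_j(z_j)$ is surjective on the common kernel of $f_1(z_1),\dots,f_{j-1}(z_{j-1})$. The common kernel $\tau$ of all the $f_j(z_j)$ is countable. The long exact sequences show that $H^i(\mathbb D_GX)$ is a quotient of $\mathrm{Ext}^i_G(X,\tau)$, which is countable by Lemma 1 b).

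It follows from the triangle that $H^*(K_1,\mathbb SX)$ is countable. By (B) it is the full linear dual of $H^*(K_1,X)$, which must therefore be finite-dimensional. So $X$ is admissible, and then so are $\mathbb SX$ and $\mathbb D_GX$. ∎

**Corollary 1.** *Let $X$ be admissible of type $FP_\infty$, with no cohomology in negative degrees. Then $H^0(X)$ has a subrepresentation $V'$ such that:*

a) *$\operatorname{Dim}(H^0(X)/V')\le r$;*

b) *$V'$ has a finite filtration by subquotients of the representations*
$$\mathrm{Ind}_{P^-}^G\big(\chi_{P^-}\otimes S^jH^i(\mathbb D_MJ_PX)\big),\qquad P\neq G .$$

*Proof.* Applying $\mathbb S$ gives a triangle $\mathbb S\partial X\to X\to\mathbb S\mathbb D_GX$. Let $V'$ be the image of $H^0(\mathbb S\partial X)$. Then b) follows from Theorem 2 b) and (B).

The quotient $H^0(X)/V'$ embeds in $H^0(\mathbb S\mathbb D_GX)$. This group is filtered by subquotients of the $S^nH^n(\mathbb D_GX)$. Only $0\le n\le r$ contribute, and the $n$-th term has dimension at most $n$. ∎

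## 5. Lower bounds for the dimension

### 5.1 A rigidity lemma

Let $O$ be the ring of integers of $F$, $\varpi$ a uniformizer, $e$ the ramification index and $\nu$ the residue degree. We regard $k[[O]]$ as the algebra of measures on $O$, and write $[y]$ for the Dirac measure at $y$. The group $O^\times$ acts by $\gamma[y]=[\gamma y]$.

Let $w$ be a real valuation on a field containing $k[[O]]$. Assume that $w$ is nonnegative on $k[[O]]$ and positive on its maximal ideal. Fix $s\geq1$ and put
$$\omega_n=\min_{y\in\varpi^nO}w([y]-1),\qquad \|g\|=\inf_{\gamma\in1+p^sO}w(\gamma g).$$
The sequence $\omega_n$ is nondecreasing, and $\omega_{n+e}=p\,\omega_n$.

**Lemma 6.** *There is a constant $C>1$, depending only on $F$ and $s$, such that $\|g\|\le C^m\omega_0$ whenever $g\in k[[O]]$ has nonzero image in $k[O/\varpi^m]$.*

*Proof.* Let $g\in k[[\varpi^mO]]$ be nonzero. Let $y_1,\dots,y_\nu$ lift an $\mathbf F_p$-basis of $\varpi^mO/\varpi^{m+1}O$, with coordinate functions $\ell_i$. Write $\ell_ig$ for the product of the measure $g$ by the function $\ell_i$. We first find a constant $C_1$ such that
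$$\|g\|\ge C_1\omega_m\quad\Longrightarrow\quad\|\ell_ig\|\ge\|g\|/C_1.\tag{1}$$

There is a class of integers $n$ modulo $e$ for which $\omega_{n+1}\ge p^{1/e}\omega_n$. If $\|g\|\ge2p^{\nu+s+1}\omega_m$, we can choose $n\ge m+es$ in this class with
$$\frac{\|g\|}{2p^{\nu+1}}<\omega_n\le\frac{\|g\|}{2p^{\nu}} .$$
Put $\eta=\min(2,p^{1/e})-1$. Let $\gamma\in1+p^sO$, $x\in\varpi^{n-m}O$ and $0\le l<\nu$.

For $y\in\varpi^mO$, we have
$$[p^lxy]-1\equiv\sum_i\ell_i(y)\,([xy_i]-1)^{p^l}$$
modulo a fixed ideal of $k[[O]]$ whose elements have valuation at least $(1+\eta)p^l\omega_n$. Multiply by $[\gamma y]$ and integrate against $g$. The left side becomes $(\gamma+p^lx)g-\gamma g$, which has valuation at least $\|g\|$. Choose an element $\lambda$ with $w(\lambda)=\omega_n$ and divide by $\lambda^{p^l}$. We get
$$w\Big(\sum_i\Big(\frac{[xy_i]-1}{\lambda}\Big)^{p^l}\gamma(\ell_ig)\Big)\ \ge\ \min(\|g\|-p^\nu\omega_n,\ \eta\omega_n)\ \ge\ \frac{\eta\|g\|}{2p^{\nu+1}} .$$

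Let $\rho(y)$ be the image of $([y]-1)/\lambda$ in the residue field of $w$. Then $\rho$ is a nonzero additive map on $\varpi^nO/\varpi^{n+1}O$. By Moore's determinant formula, for fixed $x$ the solutions $(c_i)$ of
$$\sum_ic_i\,\rho(xy_i)^{p^l}=0\qquad(0\le l<\nu)$$
are spanned by the $\mathbf F_p$-linear relations among the $\rho(xy_i)$. No nonzero such relation holds for all $x$, because $\rho\neq0$.

So the matrix of our linear system, with rows indexed by $(x,l)$, has a $\nu\times\nu$ minor of valuation $0$. Hence $w(\gamma(\ell_ig))\geq \eta\|g\|/2p^{\nu+1}$ for all $\gamma$, which proves (1).

Every function on $\varpi^mO/\varpi^{m+1}O$ is a polynomial in the $\ell_i$ of degree at most $p^\nu$. Put $C_2=C_1^{p^\nu}$. By (1), if $\|g\|\ge C_2\omega_m$, then the restriction $g'$ of $g$ to $\varpi^{m+1}O$ satisfies $\|g'\|\geq\|g\|/C_2$.

Now let $g$ be as in the lemma. Translation does not change $\|g\|$, so we may assume that $g$ has nonzero mass on $\varpi^mO$. If $\|g\|\ge C_2^m\omega_m$, then $m$ successive restrictions produce a measure $g'$ of nonzero mass with $\|g'\|>0$. This is impossible, since $g'$ is a unit. So $\|g\|<C_2^m\omega_m\le(pC_2)^m\omega_0$. ∎

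### 5.2 The inequality

We shall use the elementary estimate
$$\sum_{0\le x'<Q,\ x'\ne x}p^{v_p(x-x')}\le Q(1+\log_pQ)\qquad(0\le x<Q).\tag{2}$$

*Proof of Theorem 3.* Choose a facet of the convex hull of the roots. It gives a cocharacter $\lambda$ of $A$, an integer $h\geq1$, and linearly independent roots $\alpha_1,\dots,\alpha_r$ such that
$$\langle\alpha_i,\lambda\rangle=h,\qquad|\langle\beta,\lambda\rangle|\le h\quad\text{for every root }\beta .$$
The root groups $U_{\alpha_i}$ are $F$-vector spaces and commute with each other. Choose an $F$-line $L_i\subset U_{\alpha_i}$.

Put $V_0=0$ and $V_i/V_{i-1}=(V/V_{i-1})^{L_i}$. By (E), $V_i/V_{i-1}$ is the space of invariants of the group $G_j$ that contains $L_i$. So the $V_i$ are subrepresentations. If all products $(u_1-1)\cdots(u_r-1)$ with $u_i\in L_i$ kill $V$, then $V_r=V$ and we are done.

Suppose instead that $(u_1-1)\cdots(u_r-1)v\ne0$ for some $v$ and $u_i$. We show that $\operatorname{Dim}V\ge r$, with strict inequality if $F\ne\mathbf Q_p$.

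*a) An invariant ideal.* Write $L_i$ additively, and put $e_i=p^bu_i$ with $b$ so large that $Oe_i\subset K_1$. Let
$$\Lambda=k[[Oe_1\times\dots\times Oe_r]],\qquad y_i=[e_i]-1,\qquad y=y_1\cdots y_r .$$
The ring $\Lambda$ is regular local; let $D$ be its dimension. Put $t=\lambda(p)$. For $n$ large, put $N=p^{hn-b}$, and let $\mathfrak a\subset\Lambda$ be the annihilator of $t^nv$. Then $y^N\notin\mathfrak a$.

The vector $t^nv$ is fixed by $K_{hn+c}$ for a constant $c$. By (A),
$$\dim_k\Lambda/\mathfrak a=O(N^{\operatorname{Dim}V}).\tag{3}$$
The stabilizer of $v$ in $A$ is open and fixes $t^nv$. Since the $\alpha_i$ are independent, $\mathfrak a$ is stable under $(1+p^sO)^r$ for some $s\geq 1$ that does not depend on $n$.

*b) A valuation.* By the Briançon–Skoda theorem [LS], the integral closure of $\mathfrak a^D$ is contained in $\mathfrak a$. So $y^{\lfloor N/D\rfloor}$ is not integral over $\mathfrak a$. Hence there is a discrete valuation $w$ of $\operatorname{Frac}\Lambda$, nonnegative on $\Lambda$, with $w(\mathfrak a)>\lfloor N/D\rfloor\,w(y)$. It is positive on the maximal ideal, because $\mathfrak a$ is open. Normalize it by $w(y)=1$. For $n$ large, $w(\mathfrak a)\ge 3N/4D$.

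*c) Interpolation.* Consider an element
$$f=\sum_{0\le a_2,\dots,a_r<Q}f_a\,y_2^{a_2}\cdots y_r^{a_r}\in\mathfrak a,\qquad f_a\in k[[Oe_1]] .$$
Apply to it the elements $(\gamma,1+p^sx_2,\dots,1+p^sx_r)$, with $\gamma\in 1+p^sO$ and $0\le x_i<Q$. The variable $y_i$ is replaced by $[(1+p^sx_i)e_i]-1$. The values for $x_i$ and $x_i'$ differ by an element of valuation at most $p^{s+v_p(x_i-x_i')}$.

Lagrange interpolation in $y_2,\dots,y_r$ and (2) give
$$w(\gamma f_a)\ge \frac{3N}{4D}-rp^sQ(1+\log_pQ).$$
Take $Q=\lfloor c_1N/\log N\rfloor$, with $c_1>0$ small and independent of $n$. Identifying $Oe_1$ with $O$, we obtain
$$\|f_a\|\ge N/2D\quad\text{for all }a.\tag{4}$$

*d) Counting.* Choose a $\mathbf Z_p$-basis $z_1,z_2,\dots$ of $O$ such that $\xi=[z_1]-1$ has valuation $\omega_0$. Then $w(\gamma\xi)=\omega_0\le1$ for all $\gamma\in1+p^sO$.

If $F\ne\mathbf Q_p$, put $\xi'=[z_2]-1$, and let $m$ be maximal with $C^{em}\le N/5D$. If $F=\mathbf Q_p$, put $m=0$ and $\xi'=1$. Let $E$ be the span of the monomials $\xi^i\xi'^j$ with $0\le i<N/5D$ and $0\le j<p^m$.

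A nonzero element of $E$ has the form $\xi^ig$, where $i<N/5D$ and $g$ has nonzero image in $k[O/p^m]$. By Lemma 6, $\|\xi^ig\|\le2N/5D<N/2D$. So by (4), the space $\bigoplus_aE\,y_2^{a_2}\cdots y_r^{a_r}$ injects into $\Lambda/\mathfrak a$. Thus
$$\dim_k\Lambda/\mathfrak a\ge c_2\,p^mN^r/(\log N)^{r-1}$$
for a constant $c_2>0$. With (3), this gives $\operatorname{Dim}V\ge r$. If $F\ne\mathbf Q_p$, then $p^m$ grows like a positive power of $N$, and so $\operatorname{Dim}V>r$. ∎

Over $\mathbf Q_p$, a Heisenberg subgroup often gives a better bound.

**Lemma 7.** *Suppose that $F=\mathbf Q_p$, that the derived group is almost simple and isotropic, and that the highest root group $U_\theta$ has dimension $1$. Let $h^\vee$ be the dual Coxeter number of the absolute root system. If $G_1$ acts nontrivially on an admissible representation $V$, then $\operatorname{Dim}V\ge h^\vee-1$.*

*Proof.* The cocharacter $\theta^\vee$ grades $\operatorname{Lie}G$ in degrees $-2,\dots,2$. The positive part is a Heisenberg algebra of dimension $2m+1$, where $m=h^\vee-2$. Exponentiating a small symplectic basis of the degree $1$ part gives $x_1,\dots,x_{2m}\in K_1$. Their commutators are $z^{\pm1}$ if $|i-j|=m$ and are trivial otherwise, for a nontrivial $z\in U_\theta\cap K_1$.

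By (E), some $v\in V$ is not fixed by $U_\theta$. Put $v_n=\theta^\vee(p)^nv$. For suitable constants $b,c$, the vector $v_n$ is fixed by $K_{2n+c}$ and by all $x_j^{p^{n+c}}$. Moreover $(z-1)^Nv_n\ne0$ for $N=p^{2n-b}$.

Suppose that
$$\sum_{0\le a_i<Q} x_1^{a_1}\cdots x_{2m}^{a_{2m}}f_a(z-1)v_n=0$$
for polynomials $f_a$ of degree $<N/2$. The operator $x_j^{p^{n+c}}$ acts on the term of index $a$ as $z^{\pm p^{n+c}a_{j'}}$, where $|j-j'|=m$. Apply the product of the operators $x_j^{p^{n+c}}-z^{\pm p^{n+c}a'}$, over all $j$ and all $a'\neq a_{j'}$ in $[0,Q)$. This isolates the term of index $a$ and multiplies it by a unit times $(z-1)^d$. By (2), $d\le 2mp^{n+c}Q(1+\log_pQ)$.

For $Q=\lfloor c_1p^n/n\rfloor$ with $c_1$ small, we have $d\le N/2$, and hence $f_a=0$. So $\dim_kV^{K_{2n+c}}\ge Q^{2m}N/2$. By (A), $\operatorname{Dim}V\ge m+1$. ∎

## 6. Admissible representations of G

For each $G_j$, let $H_j$ be the group of $F$-points of the product of the connected centre and the other almost simple factors. The group $G_jH_j$ is open, normal and of finite index in $G$. The intersection $G_j\cap H_j$ is finite and central.

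**Lemma 8.** *If $W$ is a representation of $G$ fixed by $G_j$, and $W|_{H_j}\in\mathcal O(H_j)$, then $W\in\mathcal O(G)$.*

*Proof.* Put $G^\circ=G_jH_j$ and $B^\circ=B\cap G^\circ$. A constituent $W_1$ of $W|_{H_j}$ occurs in $\mathrm{Ind}_{B\cap H_j}^{H_j}\sigma$ for some irreducible finite-dimensional $\sigma$. The central group $G_j\cap H_j$ acts trivially on $W_1$, hence on $\sigma$. So $\sigma$ extends to $B^\circ$, trivially on $B\cap G_j$.

Then $W_1$ is a subquotient of $\mathrm{Ind}_{B^\circ}^{G^\circ}\sigma$. Therefore $\mathrm{Ind}_{G^\circ}^GW_1$ is a subquotient of $\mathrm{Ind}_B^G(\mathrm{Ind}_{B^\circ}^B\sigma)$, which lies in $\mathcal O(G)$. Finally, $W$ embeds in $\mathrm{Ind}_{G^\circ}^GW$. ∎

**Theorem 4.** *Suppose that $F\ne\mathbf Q_p$ or that $r=0$. If $X$ is an admissible complex of type $FP_\infty$, then the cohomology of $X$ and of $\mathbb D_GX$ lies in $\mathcal O(G)$.*

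*Proof.* We use induction on $r$. By the induction hypothesis and Theorem 2 b), $\partial X$ has cohomology in $\mathcal O(G)$. By Proposition 1 and the triangle, the assertion for $\mathbb D_GX$ then follows from the assertion for $X$.

Shift $X$ so that its lowest cohomology is $H^0(X)$. Suppose that a subrepresentation $V'\subset H^0(X)$ lies in $\mathcal O(G)$. By Proposition 1, the cone of $V'\to X$ is again admissible of type $FP_\infty$. Its lowest cohomology is $H^0(X)/V'$, and its higher cohomology is that of $X$. We call this operation *removing* $V'$. It suffices to prove that $H^0(X)\in\mathcal O(G)$, since we can then remove it and continue.

The representation $V'$ of Corollary 1 lies in $\mathcal O(G)$, by the induction hypothesis and Proposition 1. After removing it, we have $\operatorname{Dim}H^0(X)\le r$. This settles the case $r=0$.

If $r\ge1$, Theorem 3 gives a finite filtration of $H^0(X)$ whose pieces are fixed by various $G_j$. We can remove these pieces one at a time, once we prove the following claim.

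*Claim. If $X$ is admissible of type $FP_\infty$ and lies in degrees $\geq0$, then $W=H^0(X)^{G_j}$ belongs to $\mathcal O(G)$.*

Let $\rho$ be the rank of $G_j$, and put $H=H_j$. The group $G_j$ contains a torsion-free cocompact lattice $\Gamma$ [BH]. It acts freely and cocompactly on a building of dimension $\rho$.

The Euler characteristic of $\Gamma$ is nonzero [Ser], and $H^i(\Gamma,\mathbf C)=0$ for $0<i<\rho$ [Cas]. As $\Gamma$ is residually finite, we may pass to a subgroup of finite index whose Euler characteristic has absolute value at least $2$. Then $H_\rho(\Gamma,k)\ne0$.

Let $Y=k\otimes^L_{k[\Gamma]}X$, a bounded complex of representations of $H$. The subgroup $\Gamma\times H$ is closed and cocompact in $G$, and
$$\mathrm{Ext}^i_H(Y,\tau)=\mathrm{Ext}^i_G(X,\mathrm{Ind}_{\Gamma\times H}^G\tau).$$
So $Y$ is of type $FP_\infty$.

Let $Q$ be a standard parabolic subgroup of $H$, and $P$ the corresponding parabolic subgroup of $G$ that contains $G_j$. Then $J_QY=k\otimes^L_{k[\Gamma]}J_PX$, since both sides are left adjoint to induction from $\Gamma\times Q$. The split centre of the Levi subgroup of $Q$ is central in that of $P$. It therefore acts locally finitely on the cohomology of $J_QY$.

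By Proposition 3, $Y$ is admissible. By the induction hypothesis, its cohomology lies in $\mathcal O(H)$. The functor $H_\rho(\Gamma,-)$ is left exact, so
$$H_\rho(\Gamma,k)\otimes W\subset H_\rho(\Gamma,H^0(X))=H^{-\rho}(Y).$$
Thus $W|_H\in\mathcal O(H)$, and Lemma 8 proves the claim. ∎

**Remark.** Let $o$ be the ring of integers of a finite extension of $\mathbf Q_p$, with residue field $k$. Theorem 4 also covers the torsion coefficients of [Vig], for $F\neq\mathbf Q_p$. Let $V$ be an admissible torsion $o$-representation with a resolution by compact inductions of finite modules. Then $V\otimes^L_ok$ is admissible of type $FP_\infty$, so $V\otimes_ok\in\mathcal O(G)$. Hence $V$ has finite length, with constituents in $\mathcal O(G)$.

**Lemma 9.** *If $P\ne G$ and $\tau$ is admissible, then no irreducible subquotient $\pi$ of $\mathrm{Ind}_P^G\tau$ is supersingular.*

*Proof.* By (A), there is a minimal $\tau'\subset\tau$ such that $\pi$ is a subquotient of $\mathrm{Ind}_P^G\tau'$. The values of a single function generate a finitely generated representation, so $\tau'$ is finitely generated. It has an irreducible quotient $\tau'/\tau''$. By minimality, $\pi$ is a subquotient of $\mathrm{Ind}_P^G(\tau'/\tau'')$. Apply (D). ∎

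*Proof of Theorem 1.* Part 1) is Theorem 4 together with Proposition 1 and (D).

For 2), Breuil [Bre] proved that his functor is exact, with values in étale $(\varphi,\Gamma)$-modules of finite type, on representations of finite length whose constituents are subquotients of principal series. After a finite extension of $k$, this applies to any exact sequence in $\mathcal O(G)$. We conclude by 1) and Fontaine's equivalence.

For 3), Corollary 1 and Lemma 9 give $\operatorname{Dim}\pi\le r$. No $G_j$ acts trivially on $\pi$. Otherwise $\pi$ would embed in $\mathrm{Ind}_P^G(\pi|_M)$ for a proper parabolic subgroup with $N\subset G_j$, contrary to Lemma 9. So Theorem 3 gives $\operatorname{Dim}\pi\ge r$. The last assertion follows from Lemma 7, since $h^\vee-1>r$ unless the group is split of type $A$ or $C$.

For 4), let $V$ be admissible of finite presentation. By Lemma 2, Corollary 1 and the case $r=0$ of Theorem 4, $V$ is an extension of a finitely generated representation $V''$ with $\operatorname{Dim}V''\le1$ by an object of $\mathcal O(G)$.

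Suppose that $V''$ has infinite length. Being artinian, it contains a strictly increasing sequence of subrepresentations $V_i$. The multiplicity in dimension one is additive, so for some $i_0$ all the quotients $V_i/V_{i_0}$ are finite-dimensional. Their union is infinite-dimensional and is fixed by $G_1$. It is also fixed by an open subgroup of $H_1$, because $V''$ is finitely generated and $H_1$ is compact modulo the centre. This contradicts admissibility, and completes the proof of Theorem 1. ∎
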